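# Ihara's lemma for unitary Shimura varieties via the Hodge bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ihara's lemma, in the form proposed by Clozel, Harris and Taylor, for the mod $l$ cohomology of compact unitary Shimura varieties of any rank and signature, under a large image hypothesis and an explicit lower bound on $l$. The result applies at split places $\mathfrak p\nmid l$ where the residual representation is tame. Nothing is assumed about $\mathrm{Nm}(\mathfrak p)$ modulo $l$, the Frobenius at $\mathfrak p$, or the level at $l$. We deduce cases of the original conjecture for definite groups. The proof uses the Chern class of a Hodge line bundle, Taylor–Wiles primes, and cusp forms over function fields.

## 1. Introduction

Let $p\nmid N$ and $l$ be distinct primes. Pullback along the two degeneracy maps gives
$$H^1(X_0(N),\mathbb F_l)^2\to H^1(X_0(Np),\mathbb F_l),$$
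and Ihara's lemma says that this map is injective at every non-Eisenstein maximal ideal. Diamond and Taylor [DT] proved the analogue for Shimura curves over $\mathbb Q$, under conditions at $l$. Manning and Shotton [MS] treated totally real fields and any level at $l$, when the residual image contains $SL_2(\mathbb F_l)$.

In the tower of all levels at $p$, the lemma forbids non-generic subrepresentations of $GL_2(\mathbb Q_p)$. This is the form expected in higher rank. Let $G$ be a unitary similitude group of rank $n$ for a CM field $F$, with compact Shimura varieties $X_K$ of dimension $d$. Let $GL_n(F_{\mathfrak p})$ be a factor of $G(\mathbb Q_p)$, as in §2.1.

**Conjecture (Ihara's lemma).** *If $\mathfrak m$ is non-Eisenstein, then every irreducible $GL_n(F_{\mathfrak p})$-subrepresentation of*
$$\varinjlim_{K_{\mathfrak p}}H^d(X_{K^{\mathfrak p}K_{\mathfrak p}},\overline{\mathbb F}_l)_{\mathfrak m}$$
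*is generic.*

For $d=0$ this is [CHT, Conjecture B]. For signature $(1,n-1)$ see [Bo2, §7]. Let $\Phi^{\rm nc}$ be the set of infinite places at which $G$ is indefinite. We prove:

**Theorem 1.1.** *Suppose that $d>0$, that $\bar\rho_{\mathfrak m}$ is $\Phi^{\rm nc}$-large, and that*
$$l>\max(5,n,[F:\mathbb Q])\ \text{ if }\ \#\Phi^{\rm nc}=1,\qquad l>n\,3^{n[F:\mathbb Q]}\ \text{ otherwise.}$$
*If $\bar\rho_{\mathfrak m}$ is unramified or tamely ramified at $\mathfrak p$, then Ihara's lemma holds at $\mathfrak p$.*

Roughly, "large" means that the conjugates of $\bar\rho_{\mathfrak m}$ at the indefinite places have independent images of type $SL_n$ (Definition 2.2). We do not treat small images, wild ramification, or $\mathfrak p\mid l$.

The closest earlier result in higher rank is due to Yang [Ya]. It treats definite groups when $l$ is banal at $\mathfrak p$, the residual Frobenius is regular semisimple, $F_{\mathfrak p}\ne\mathbb Q_p$ is unramified, and $\mathfrak m$ is cohomologically generic. Yang notes that the method extends to indefinite groups under similar conditions. Boyer [Bo1, Bo3] studies the conjecture under other hypotheses, through varieties of signature $(1,n-1)$. Theorem 1.1 allows every signature. It includes the case where $\mathrm{Nm}(\mathfrak p)\equiv1\pmod l$ and $\bar\rho_{\mathfrak m}|_{G_{F_\mathfrak p}}$ is trivial, which is the local situation needed in [CHT].

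From [MS] we take the plan of combining Taylor–Wiles primes with geometry to prove a flatness statement over a local deformation ring. There the ring is regular and belongs to an auxiliary prime. Ours is the singular ring $R_{\mathfrak p}$ at $\mathfrak p$ itself. We show that the module $W$ of Whittaker vectors has finite projective dimension over it.

The tool is cup product with the equivariant Chern class of a Hodge line bundle $\omega$. It yields a global Galois cohomology class $c$ with coefficients in $\mathrm{ad}(1)\otimes\mathrm{Ext}^1(W,W)$, which the Hodge–Tate period map lets us compute locally. At $\mathfrak p$, Whittaker vectors see only the open Schubert cell. There $\omega$ is trivial, so $c$ vanishes. At a Taylor–Wiles prime only the ordinary locus contributes, and $c$ is an explicit Kummer class. Global reciprocity then allows $W$ to be deformed in the directions normal to $\operatorname{Spec}R_{\mathfrak p}$, and this forces finite projective dimension.

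It remains to show that finite projective dimension implies Ihara's lemma. This implication is local. We prove it by passing to a global function field, where Fourier expansions are available.

The class $c$ is a relative of Flach's classes [Fl], and of the derivations that Mazur and Weston [We] build from them. The calculation at $\mathfrak p$ follows the geometric Casselman–Shalika formula [FGV]. The use of Whittaker vectors in families comes from Emerton and Helm [EH], and Lemma 5.2 is modelled on the weak liftings of [ADS].

### 1.1. Applications

The theorem gives the statement about degeneracy maps.

**Corollary 1.2.** *In the situation of Theorem 1.1, let $K_{\mathfrak p}=GL_n(\mathcal O_{F,\mathfrak p})$, and let $K_0(\mathfrak p)$ be the corresponding Iwahori level. Then the $n!$ degeneracy maps give an injection*
$$H^d(X_K,\overline{\mathbb F}_l)_{\mathfrak m}^{\oplus n!}\hookrightarrow H^d(X_{K_0(\mathfrak p)},\overline{\mathbb F}_l)_{\mathfrak m}.$$

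It also gives cases of the original conjecture, including groups attached to division algebras.

**Corollary 1.3.** *Let $G$ be as in §2.1, with $G(\mathbb R)$ compact modulo its centre. Suppose that $l>n\,3^{n[F:\mathbb Q]}$, and that $\bar\rho_{\mathfrak m}$ is $\Psi$-large for some set $\Psi$ of two infinite places. If $\bar\rho_{\mathfrak m}$ is tame at $\mathfrak p$, then Ihara's lemma holds at $\mathfrak p$.*

### 1.2. Outline of the paper

Section 2 contains the two geometric calculations. Section 3 proves the local implication. Section 4 constructs $c$ and applies reciprocity. Section 5 contains two lemmas in commutative algebra, and section 6 proves the results above.

### 1.3. Notation

Let $k=\overline{\mathbb F}_l$, let $\mathcal O$ be its ring of Witt vectors, and put $\Lambda=\mathcal O/l^m$. Let $\bar E\cong\mathbb C$ be an algebraic closure of $\mathcal O[1/l]$. Cohomology, deformation theory and Galois duality over $\mathcal O$ are obtained from the case of finite residue fields by extension of scalars. Derivations are continuous and $\mathcal O$-linear.

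We write $G_L$ for the absolute Galois group of a field $L$, and $\epsilon$ for the $l$-adic cyclotomic character. The symbol $\mathrm{rec}(\pi)$ denotes the Langlands parameter of $\pi\otimes|\det|^{(1-n)/2}$. The local Artin map is suppressed from the notation.

## 2. Shimura varieties

**2.1.** Let $F=F^+F_0$, with $F^+$ totally real and $F_0\subset\overline{\mathbb Q}$ imaginary quadratic. Let $\tilde F$ be the Galois closure of $F$, and put $\Phi=\mathrm{Hom}_{F_0}(F,\overline{\mathbb Q})$. Let $G$, with centre $Z$, be the similitude group of a PEL datum $(D,*,V,\langle\,,\rangle,h)$ of type A and rank $n\ge2$, where $D$ has centre $F$. We assume that $G/Z$ is anisotropic and that one of the following holds:

- $D=F$;
- $V=D$ is a division algebra, each of whose completions is split or a division algebra.

Let $(a_\tau,n-a_\tau)_{\tau\in\Phi}$ be the signature. Then $\Phi^{\rm nc}=\{\tau:0<a_\tau<n\}$ and $d=\sum a_\tau(n-a_\tau)$. Until §6.4 we assume that $d>0$. We fix $\tau_0\in\Phi^{\rm nc}$ and use it to embed $F$ in $\overline{\mathbb Q}$.

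If a prime $q$ splits in $F_0$ and $u\mid q$ is a place of $F_0$, then $G(\mathbb Q_q)$ is the product of $\mathbb Q_q^\times$ and of inner forms of the groups $GL_n(F_w)$ for $w\mid u$. Fix a prime $p\ne l$ split in $F_0$, and a place $\mathfrak p\mid p$ of $F$ at which $D$ splits. Let $N\subset GL_n(F_{\mathfrak p})$ be the upper unipotent group, and $\psi:N\to\mathcal O^\times$ a nondegenerate character.

**2.2.** All levels are neat, and cohomology is taken over $\overline{\mathbb Q}$ unless stated otherwise. A symbol such as $X_{K^{\mathfrak p}}$ denotes the limit over the omitted levels. Let $S$ be a finite set of primes containing $l$, $p$, and those at which the datum or the level is ramified. Let $\mathbb T^S$ be the spherical Hecke algebra over $\mathcal O$ away from $S$.

**Theorem 2.1.** *Let $\pi$ be an automorphic representation contributing to $H^*(X_K,\bar E)$. There are a character $\chi_\pi$ of $G_{F_0}$ and a semisimple representation $\rho_\pi:G_F\to GL_n(\bar E)$, unramified outside $S$, with $\rho_\pi^c\cong\rho_\pi^\vee\epsilon^{1-n}$ and the following properties. Let $q\neq l$ split in $F_0$, let $u\mid q$, and let $w\mid u$ be a place at which $D$ splits.*

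1. *The component of $\chi_\pi$ at $u$ is the $\mathbb Q_q^\times$-component of $\pi_q$, and $\mathrm{WD}(\rho_\pi|_{G_{F_w}})^{\rm ss}\cong\mathrm{rec}(\pi_w)^{\rm ss}$.*
2. *If $\rho_\pi$ is irreducible, then $\pi_w$ is generic and $\mathrm{WD}(\rho_\pi|_{G_{F_w}})^{F\text{-ss}}\cong\mathrm{rec}(\pi_w)$.*

This combines base change with local-global compatibility [Ca]. For base change see [Shi] when $D=F$, and [CL] and [CH, §5] otherwise.

**2.3.** Fix a maximal ideal $\mathfrak m\ni l$ of $\mathbb T^S$. Suppose that its eigenvalues at primes split in $F_0$ are those of a representation $\bar\rho=\bar\rho_{\mathfrak m}:G_F\to GL_n(k)$. Each embedding $\tau$ of $F$ gives a conjugate $\bar\rho^\tau$ of $\bar\rho|_{G_{\tilde F}}$, with the same image.

**Definition 2.2.** For nonempty $\Psi\subset\Phi$, we call $\bar\rho$ *$\Psi$-large* if, after conjugation, there is a finite field $k_0$ such that
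$$SL_n(k_0)\subset\bar\rho(G_{\tilde F})\subset k^\times GL_n(k_0)$$
and the image of $(\bar\rho^\tau)_{\tau\in\Psi}$ contains $SL_n(k_0)^\Psi$.

**2.4.** Let $F'\supset\tilde F$ be a number field, and $\mathcal A$ the universal abelian scheme. Put
$$\omega=\det\mathcal Hom\big(\mathrm{Lie}(\mathcal A)_{\tau_0},\ \omega_{\mathcal A^\vee,\tau_0}\big).$$
Quasi-isogenies act on this line bundle, so it is Hecke-equivariant. The Kummer sequence gives an equivariant Chern class in $H^2(\,\cdot\,,\Lambda(1))$. We write $\lambda$ for cup product with this class. It is a morphism in the derived category of smooth representations of the Hecke and Galois groups together.

Let $v$ be a finite place of $F'$ at which $D$ splits, and let $C$ be the completed algebraic closure of $F'_v$. At infinite level at the prime below $v$, the Hodge–Tate sequence
$$0\to\mathrm{Lie}(\mathcal A)(1)\to T\mathcal A\otimes\mathcal O_X\to\omega_{\mathcal A^\vee}\to0$$
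defines the period map $\pi_{HT}$ to a flag variety $\mathrm{Fl}$ [CS]. The $\tau_0$-factor of $\mathrm{Fl}$ is a Grassmannian $\mathrm{Gr}$ of subspaces of $C^n$. Let $\pi_0$ be the resulting map to $\mathrm{Gr}$.

The sequence identifies $\omega$ with a Tate twist of $\pi_0^*\mathcal L$, where $\mathcal L$ is the $[D:F]$-th power of the anticanonical bundle. This identification respects the Hecke and Galois actions. The centre, and all factors of $G(\mathbb A_f)$ but one, act trivially on $(\mathrm{Gr},\mathcal L)$.

**2.5.** We first compute $\lambda$ at $\mathfrak p$.

**Proposition 2.3.** *Let $v$ lie above $\mathfrak p$ or $\mathfrak p^c$. On $R\Gamma(X_{K^{\mathfrak p},C},\Lambda)_{N,\psi}$, the morphism $\lambda$ is cup product with a class in $H^2(G_{F'_v},\Lambda(1))$. This holds equivariantly for $G_{F'_v}$, the centre, and the Hecke action away from $p$.*

*Proof.* The two cases differ by dualizing the standard representation, so let $v\mid\mathfrak p$. On the open Schubert cell, $\mathcal L$ has a nowhere vanishing $N$-invariant section defined over $F'_v$. Over that cell, the Chern class of $\omega$ is therefore the Chern class of a Tate twist of $C$. By excision it suffices to prove that
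$$R\Gamma_c(\mathcal C,R\pi_{0*}\Lambda)_{N,\psi}=0\tag{2.1}$$
for every other Schubert cell $\mathcal C$. By Hochschild–Serre we may work on $X_{K^p}$.

Consider the Fargues–Fontaine curve of $F_{\mathfrak p}$, with structure sheaf $\mathscr O$ and the point $\infty$ given by $\tau_0$. To a subspace of $C^n$ attach the bundle $\mathcal E\subset\mathscr O^n$ of sections whose value at $\infty$ lies in it. This defines $\mathrm{Gr}\to\mathrm{Bun}_{n,C}$.

By [DHKZ, Theorem I], $X_{K^p}$ is equivariantly the fibre product over $\mathrm{Bun}_G$ of $\mathrm{Fl}$ and the Igusa stack. A point of $\mathrm{Fl}$ modifies the trivial bundle at distinct points indexed by $\Phi$, and we may perform the modification at $\tau_0$ first. Thus $\pi_0$ is pulled back from a qcqs morphism to an open substack of $\mathrm{Bun}_{n,C}$. By base change [Sc], $R\pi_{0*}\Lambda$ is equivariantly pulled back from $\mathrm{Bun}_{n,C}$.

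Let $I\subset\{1,\dots,n\}$ be the set of jumps defining $\mathcal C$. On $\mathcal C$, the bundle $\mathcal E$ has a flag whose $j$-th graded piece is $\mathscr O$ for $j\in I$ and $\mathscr O(-\infty)$ otherwise. Let $\mathcal B$ be the stack of flagged bundles with graded pieces identified with these. We obtain $g:[\mathcal C/N]\to\mathcal B$, and $R\pi_{0*}\Lambda=g^*\mathcal F$ on $[\mathcal C/N]$ for some $\mathcal F$.

Successive extensions of $\mathscr O$ are the same as $N$-torsors [FS, II.2]. So the fibre of $g$ at $\mathcal E$ classifies the bundles $\mathcal E\subset\mathcal E'\subset\mathcal E(\infty)$ with all graded pieces $\mathscr O$. This is the Schubert cell with jumps outside $I$, an affine space. In particular $g$ is cohomologically smooth.

Let $\mathcal K$ be the local system on $[\mathcal C/N]$ defined by $\psi^{-1}$. On a geometric fibre of $g$ it is $\bigotimes_j\mathcal K_j$, where $\mathcal K_j$ depends only on the subquotient of $\mathcal E'$ in positions $j,j+1$. If $j\in I$ and $j+1\notin I$, this subquotient is described by one of the echelon coordinates of the cell. Otherwise it is constant.

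As $\mathcal C$ is not open, some $j$ is of the first kind. The corresponding subquotient of $\mathcal E$ is $\mathscr O\oplus\mathscr O(-\infty)$. Splitting it is equivalent to choosing the subquotient of $\mathcal E'$ together with a splitting of that. Hence the $F_{\mathfrak p}$-torsor over $\mathbb A^1$ defining $\mathcal K_j$ is the Banach–Colmez space of $\mathscr O(1)$, a perfectoid open disc. Translations act trivially on its compactly supported cohomology, while $\psi$ is nontrivial on the $j$-th root group. So $R\Gamma_c(\mathbb A^1,\mathcal K_j)=0$.

The Künneth formula on the fibres now gives $Rg_!(\mathcal K\otimes g^!\Lambda)=0$. Therefore
$$R\mathrm{Hom}(g^*\mathcal F\otimes\mathcal K,\Lambda)=R\mathrm{Hom}\big(\mathcal F\otimes Rg_!(\mathcal K\otimes g^!\Lambda),\Lambda\big)=0.$$
By Poincaré duality on $\mathcal C$, the left side is a shift of the $\Lambda$-dual of the complex in (2.1). ∎

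**2.6.** Let $q\notin S$ split completely in $F'$, with $q\equiv1\pmod l$, and let $v\mid q$. Let $T$ be the diagonal torus of $G_{\mathbb Q_q}=\mathbb G_m\times\prod_\Phi GL_n$. Let $\bar\eta:T(\mathbb Q_q)\to k^\times$ be an unramified character whose $n$ components in each factor $GL_n$ are distinct.

For a smooth representation $V$, define $J(V)$ in three steps. Take the Jacquet module, normalized with $q^{1/2}\equiv1\pmod l$. Take invariants under the prime-to-$l$ part of $T(\mathbb Z_q)$. Then localize at $\bar\eta$. The functor $J$ is exact, and it kills every irreducible $k$-representation except the principal series of $\bar\eta$.

**Theorem 2.4** ([CS], [Ko], [HL]). *Let $K^q$ be any neat level.*

1. *At hyperspecial level at $q$, the localization of $H^i(X_K,k)$ at the Hecke eigenvalues of $\bar\eta$ vanishes for $i\ne d$.*
2. *The complex $JR\Gamma(X_{K^q},\Lambda)$ is concentrated in degree $d$.*
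3. *Restriction to $\pi_{HT}^{-1}(\mathrm{Fl}(\mathbb Q_q))$ becomes an isomorphism after applying $J$.*

Part (3) says that only the ordinary Newton stratum contributes. The statements at infinite level are in [HL] for coefficients $k$, and follow for $\Lambda$ by dévissage.

Let $\varphi\in G_{\mathbb Q_q}$ be a geometric Frobenius fixing the $q$-power roots of unity. Below, $\mu$ is the Hodge cocharacter or its inverse. This choice and the signs $\pm$ depend on conventions only, and not on $q$, $v$ or $x$. We order the signature so that $\mu_\tau$ is $(1^{a_\tau},0^{n-a_\tau})$ modulo the centre.

The $T$-fixed points $x\in\mathrm{Fl}$ correspond to the conjugates $\mu_x$ of $\mu$ in $X_*(T)$. Let $I_x\subset\{1,\dots,n\}$ be the subset of size $a_{\tau_0}$ given by the $\tau_0$-component of $\mu_x$. In terms of the $\tau_0$-component of $t\in T$, put
$$\kappa_x(t)=\prod_{i\in I_x,\ j\notin I_x}(t_i/t_j)^{\pm[D:F]}.$$
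This is the character by which $T$ acts on $\mathcal L_x$.

**Proposition 2.5.** *The complex $JR\Gamma(X_{K^q},\Lambda)$ has a filtration, equivariant for $T(\mathbb Q_q)$, $G_{\mathbb Q_q}$ and the Hecke action away from $q$, and preserved by $\lambda$. Its graded pieces $\mathrm{gr}_x$ are concentrated in degree $d$. Moreover:*

1. *$\varphi$ acts on $H^d(\mathrm{gr}_x)$ as $q^{\pm d/2}\mu_x(q)$.*
2. *$\lambda$ acts on $\mathrm{gr}_x$ by the Chern class of a $C$-line on which $T(\mathbb Q_q)$ acts by $\kappa_x$, Galois acts by a Tate twist, and the Hecke action away from $q$ is trivial.*

*Proof.* Use Theorem 2.4(3), and filter $\mathrm{Fl}(\mathbb Q_q)$ by its Bruhat cells. The cell of $x$ contributes the compact induction of $R\Gamma(\pi_{HT}^{-1}(x),\Lambda)$ from the stabilizer of $x$ in the Borel subgroup. Sections over a profinite set form an exact functor, so the filtration is exact on each cohomology group. The graded pieces are therefore concentrated in degree $d$. Part (2) follows from §2.4.

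By [CS, Theorem 4.4.4], the fibre over $x$ has the cohomology of the perfect Igusa variety over $\mathbb F_q$. This variety classifies identifications of $\mathcal A[q^\infty]$ with a fixed product of copies of $\mu_{q^\infty}$ and $\mathbb Q_q/\mathbb Z_q$. The comparison uses a basis of $\mathbb Z_q(1)$, which $\varphi$ fixes. Frobenius on the Igusa variety is induced by the Frobenius isogeny of that product, which is $q$ on one part and $1$ on the other. So $\varphi$ acts on the cohomology of the fibre as $\mu_x(q)$.

In passing to the normalized Jacquet module, each of the $d$ roots that are positive on $\mu_x$ contributes the same factor $q^{\pm1/2}$. This gives (1). ∎

## 3. Whittaker vectors and local deformation rings

In this section $l>\max(5,n)$. Let $L/\mathbb Q_p$ be finite, with residue field $k_L$, and let $\bar\rho:G_L\to GL_n(k)$ be tame. Let $R_L$ be the ring of framed lifts whose determinant is the Teichmüller lift of $\det\bar\rho$. It is an $\mathcal O$-flat complete intersection of dimension $n^2$ [Sho, Theorem 2.5].

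All lifts of $\bar\rho$ are tame. A choice of uniformizer identifies the tame Galois groups of $L$ and $L_1=k_L((t))$, so $R_L=R_{L_1}$. The definitions below apply to both fields.

### 3.1. Whittaker vectors

Let $K(1)$ be the first congruence subgroup of $GL_n(\mathcal O_L)$, and $\mathcal H$ its Hecke algebra over $\mathcal O$. Choose $\psi$ so that on $N(\mathcal O_L)$ it is inflated from a nondegenerate character of $N(k_L)$. Let $e\in\mathcal H$ be the idempotent of that character, and put
$$W(V)=eV^{K(1)}.$$
Let $P$ be the mirabolic subgroup. The pro-$p$ group $P_0=N(\mathcal O_L)(P\cap K(1))$ carries the character $\psi$ through its quotient $N(k_L)$.

**Lemma 3.1.** *For every smooth $\mathcal O[P]$-module $V$, the map $V^{P_0,\psi}\to V_{N,\psi}$ is bijective. Hence $W$ is a direct summand of the functor $V\mapsto V_{N,\psi}$. If $\pi$ is irreducible, generic and of depth zero over $\bar E$, then $W(\pi)$ is a line.*

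*Proof.* View $V$ as a sheaf on the dual of the unipotent radical $U=L^{n-1}$ of $P$. Its $(U\cap P_0,\psi)$-isotypic part consists of the sections over the characters that agree with $\psi$ on $U\cap P_0$. The group $P_0\cap GL_{n-1}$ permutes these characters transitively, and the stabilizer of $\psi$ is the group $P_0$ for $n-1$. The first claim follows by induction. Averaging over $K(1)$ gives the second.

Finally, $\pi$ is the unique generic constituent of a representation induced from a depth zero cuspidal. The $K(1)$-invariants of that representation are induced from a cuspidal representation of a finite Levi subgroup, so $e$ does not kill them. ∎

### 3.2. Families

**Definition 3.2.** A *family* is an admissible, $\mathcal O$-torsion free representation $\Pi$ of $GL_n(L)$ with a commuting action of $R_L$, subject to the following condition. The space $\Pi\otimes\bar E$ is a finite direct sum of irreducible generic representations $\pi$, on each of which $R_L$ acts by a point $x$ with $\mathrm{WD}(\rho_x)^{F\text{-ss}}\cong\mathrm{rec}(\pi)$.

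Such points $x$ are smooth points of $R_L[1/l]$ [BLGGT, Lemma 1.3.2]. The reduction $\Pi/l$ has finite length and depth zero.

**Theorem 3.3.** *Let $\Pi$ be a family such that $W(\Pi)$ has finite projective dimension over $R_L$. Then every irreducible subrepresentation of $\Pi/l$ is generic.*

The algebras $\mathcal H$ for $L$ and $L_1$ are isomorphic, by a map that matches the elements of $GL_n(k_L)$ and the double cosets of diagonal powers of the uniformizers ([Le]; see also [Gan, §3]). We identify them.

**Lemma 3.4.** *For each $h\in e\mathcal He$ there is $z_h\in R_L$ with the following property. Let $x$ be an $\bar E$-point of $R_L$, and let $\pi$ be the irreducible generic representation of $GL_n(L)$ or $GL_n(L_1)$ with the semisimple parameter of $\rho_x$. Then $h$ acts on $W(\pi)$ by $x(z_h)$.*

*Proof.* By Lemma 3.1, $h$ defines an endomorphism of the functor $V\mapsto V_{N,\psi}$, hence of the Gelfand–Graev representation. For $L$, this endomorphism comes from the integral Bernstein centre [He, Theorem 5.2]. That centre maps to $R_L$ compatibly with the local Langlands correspondence [HM]. This defines $z_h$.

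It remains to see that the isomorphism of Hecke algebras preserves semisimple parameters. For a standard parabolic subgroup, the level one vectors in the Jacquet module of $\pi$ are the invariants of $\pi^{K(1)}$ under the finite unipotent radical. The centre of the Levi subgroup acts through the elements and double cosets above. So cuspidal supports are matched, when described by finite cuspidal representations and central characters. The parameter of a depth zero cuspidal is given in these terms by the same formula for both fields [BH]. ∎

### 3.3. A family from a function field

**Proposition 3.5.** *There are a family $\Pi_1$ for $L_1$, and a quotient $R_1$ of a power series ring over $R_L$ by a regular sequence, such that:*

1. *$W(\Pi_1)\cong R_1$ as $R_L$-modules;*
2. *$W(\sigma)\ne0$ for every irreducible subrepresentation or quotient $\sigma$ of $\Pi_1/l$.*

*Proof.* Choose a finite field $k_0$ over which $\bar\rho$ is defined. By [MB] there are a global function field $F_1$, a place $\mathfrak p_1$ with completion $L_1$, and a surjection $\bar\rho_1:G_{F_1}\to GL_n(k_0)$ restricting to $\bar\rho$ at $\mathfrak p_1$. Let $\Sigma$ consist of $\mathfrak p_1$ and the ramified places. Let $R_1$ be the universal ring of deformations unramified outside $\Sigma$ with Teichmüller determinant.

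By [dJ, Theorem 3.5] and [Ga], $R_1$ is a finite flat complete intersection over $\mathcal O$. By [La], its $\bar E$-points correspond to cuspidal representations and are pure. Purity gives $H^1(G_{F_1,\Sigma},\mathrm{ad}^0\rho_x)=0$, so $R_1$ is reduced.

The global and local Euler characteristics vanish, as does $H^0(G_{F_1},\mathrm{ad}^0\bar\rho_1(1))$. The usual relative presentation therefore expresses the framed ring $R_1[[y_1,\dots,y_{n^2-1}]]$ over $R_L$ with equally many generators and relations. These relations, together with lifts of the $y_i$, form a regular sequence by a dimension count.

Let $\mathcal V$ be the module of smooth $\mathcal O$-valued functions on $GL_n(F_1)\backslash GL_n(\mathbb A_{F_1})$ that are spherical outside $\Sigma$, have the corresponding central character, and have compact support modulo the centre. Let $\mathfrak m_1$ be the Hecke maximal ideal of $\bar\rho_1$. We claim that $\mathcal V_{\mathfrak m_1}$ is a direct summand of $\mathcal V$ consisting of cusp forms.

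At a fixed level, the non-cuspidal spectrum lies in finitely many families induced from unramified twists of cusp forms on proper Levi subgroups. Each family gives a homomorphism from the Hecke algebra to a Laurent polynomial ring over a finite extension of $\mathcal O$. This homomorphism is finite, as one sees from a single Hecke polynomial. The $k$-points of the target give reducible Galois representations. By lying over, some Hecke operator outside $\mathfrak m_1$ kills all these families. It maps the functions of that level into the cusp forms, which are finite over $\mathcal O$. This proves the claim. The Hecke algebra acting on $\mathcal V_{\mathfrak m_1}$ is $R_1$.

The claim also holds for the contragredient eigensystem. Comparing ranks at pro-$p$ levels at $\Sigma$, we see that both $\mathcal V_{\mathfrak m_1}/l$ and its smooth dual consist of $k$-valued cusp forms.

Let $\Pi_1$ be the part of $\mathcal V_{\mathfrak m_1}$ that is $(P_0,\psi)$-isotypic at every place of $\Sigma\setminus\{\mathfrak p_1\}$. It is a family, and a direct summand. By Lemma 3.1, $W$ agrees with the Whittaker functor on $\Pi_1$, hence on its subquotients.

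The adelic unipotent quotients are pro-$p$. So a $k$-valued cusp form $f$ has a Fourier expansion
$$f(g)=\sum_{\gamma\in N(F_1)\backslash P(F_1)}\mathscr W_f(\gamma g).$$
Every nonzero $GL_n(L_1)$-stable space of such forms therefore has a nonzero Whittaker functional. Applying this to $\Pi_1/l$ and its dual proves (2).

Choose a diagonal $t\in P(\mathbb A_{F_1})$ that conjugates the global Whittaker character to one which is $\psi$ at $\Sigma$ and unramified elsewhere. Define
$$W(\Pi_1)\to\mathrm{Hom}_{\mathcal O}(R_1,\mathcal O),\qquad f\mapsto\big(a\mapsto\mathscr W_{af}(t)\big).$$
Suppose that $f$ lies in the kernel of the reduction of this map modulo $l$. By Shintani's formula outside $\Sigma$ and Lemma 3.1 at $\Sigma$, the function $\mathscr W_f$ vanishes on $P(F_{1,\Sigma})GL_n(\mathbb A_{F_1}^\Sigma)$. Then so does $f$, and $f=0$ by weak approximation.

Thus the map is injective modulo $l$. Its source is a faithful module over the reduced ring $R_1$, so comparing ranks shows that it is bijective. As $R_1$ is Gorenstein, (1) follows. ∎

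### 3.4. Proof of Theorem 3.3

For $h_1,\dots,h_s\in\mathcal H$, consider the natural maps
$$W(V)^s\xrightarrow{\ \beta=(h_je)\ }V^{K(1)}\xrightarrow{\ \alpha=(eh_i)\ }W(V)^s.$$
By Proposition 3.5(2) and Lemma 3.1, we can choose the $h_i$ so that $\alpha$ is injective and $\beta$ is surjective, both for $V=\Pi_1/l$ and for $V=\Pi\otimes\bar E$. By Lemma 3.4 there is one matrix $z\in M_s(R_L)$ giving $\alpha\beta$ on every family. Let $M$ be its cokernel.

We check the hypotheses of Lemma 5.1 for the base change of $M$ to the power series ring of Proposition 3.5. First, $M\otimes R_1$ is the cokernel of $\alpha$ for $\Pi_1$, so it is $\mathcal O$-torsion free.

Next let $x_0$ be a point occurring in $\Pi_1$. At any point $x$, the rank of $z(x)$ is at most the dimension of the $K(1)$-invariants of the standard module of $\rho_x$. Near $x_0$ this dimension is constant, because the inertial type and monodromy are constant [BLGGT, Lemma 1.3.4]. At $x_0$ the standard module is irreducible and equality holds. So $z$ has constant rank near $x_0$, and $M$ is free there.

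By Lemma 5.1, $M$ is maximal Cohen–Macaulay or zero. As $R_L$ is Gorenstein, $M$ is an arbitrarily high syzygy. Since $W(\Pi)/l$ has finite projective dimension, $\mathrm{Tor}_1^{R_L}(M,W(\Pi)/l)=0$. Hence $M\otimes W(\Pi)$ is torsion free, which means that $zW(\Pi)^s$ is saturated in $W(\Pi)^s$.

Now $\alpha(\Pi^{K(1)})$ contains $zW(\Pi)^s$ and has the same rank, so the two are equal. Thus $\alpha$ is injective for $\Pi/l$. An irreducible $\sigma\subset\Pi/l$ has $\sigma^{K(1)}\ne0$, and therefore $W(\sigma)\ne0$. ∎

## 4. Taylor–Wiles primes and reciprocity

We now assume the hypotheses of Theorem 1.1. Enlarging $S$ only enlarges the localized cohomology. So we may assume that
$$Z(\mathbb A_f)=Z(\mathbb Q)Z(\mathbb Q_S)Z(\hat{\mathbb Z}^S).$$

### 4.1. Regular elements

Let $F_\rho$ be the extension of $\tilde F(\zeta_l)$ cut out by all the conjugates $\bar\rho^\tau$. Let $\Gamma$ be the last term of the derived series of $\mathrm{Gal}(F_\rho/\tilde F)$. From now on $F'=F_\rho^\Gamma$. This field is Galois over $\mathbb Q$ and contains $\zeta_l$.

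A subdirect product of nonabelian simple groups is a product of diagonal subgroups. Hence $\Gamma$ is a perfect central extension, with kernel of order prime to $l$, of $PSL_n(k_0)^b$ for some $b\le[F:\mathbb Q]$. Moreover $l\nmid[F':\mathbb Q]$. Each projective representation $\bar\rho^\tau$ factors through one simple factor. Different elements of $\Phi^{\rm nc}$, or of any Galois conjugate of this set, use different factors.

Call $\sigma\in G_{F'}$ *regular* if all its $G_{\mathbb Q}$-conjugates have distinct eigenvalues on $\bigotimes_{\Phi^{\rm nc}}\wedge^{a_\tau}\bar\rho^\tau$. They then have distinct eigenvalues on $\bar\rho$.

**Lemma 4.1.** *Regular elements exist and generate $G_{F'}$.*

*Proof.* Automorphisms of $PSL_n(k_0)$ change the eigenvalues of an element, up to a common scalar, only by a field automorphism and by inversion.

Suppose that $\#\Phi^{\rm nc}=1$, and put $s=\#k_0$. In each simple factor take an element with eigenvalues $\zeta^{s^i}$, $0\le i<n$, where $\zeta$ has order $1+s+\dots+s^{n-1}$. The products over distinct proper subsets are distinct.

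Otherwise let $\zeta$ generate $\mathbb F_l^\times$. In the $j$-th factor, $0\le j<b$, take $\mathrm{diag}(\zeta^{n3^{nj+i}})_{0\le i<n}$, rescaled to have determinant one. A coincidence of eigenvalues would give $l-1\mid n\sum_{i<nb}e_i3^i$, with the $e_i\in\{0,\pm1\}$ not all zero. The bound on $l$ excludes this.

In both cases the element is nontrivial in each simple factor. So its conjugates generate the perfect group $\Gamma$. ∎

If $q\notin S$ splits completely in $F'$ and has regular Frobenius, then §2.6 applies with $\bar\eta$ a Satake parameter of $\mathfrak m$. In particular, cohomology localized at $\mathfrak m$ is concentrated in degree $d$ at every level. It is therefore torsion free and compatible with reduction modulo $l^m$. With any of our coefficient rings, the cohomology at one level is the module of invariants in that at a deeper level.

### 4.2. The Galois action

For $\pi$ contributing at $\mathfrak m$, define a representation of $G_{F'}$ by
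$$r_\pi=\chi'_\pi\otimes\bigotimes_{\tau\in\Phi^{\rm nc}}\wedge^{a_\tau}\rho_\pi^\tau.$$
Here $\chi'_\pi$ is a fixed product of powers of $\chi_\pi$, $\epsilon$ and the $\det\rho_\pi^\tau$. It is chosen so that $r_\pi(\varphi)$ has eigenvalues $q^{\pm d/2}\eta(\mu_x(q))$ when $\pi_q$ is the unramified principal series of $\eta$. The exponent of $\epsilon$ is an integer, since $a(n-a)\equiv a(n-1)\pmod2$.

Let $\mathbb T$ be the image of the Hecke algebra on $H=H^d(X_K,\mathcal O)_{\mathfrak m}$. It is reduced. Since $\bar\rho$ is irreducible, the $\rho_\pi$ and $r_\pi$ glue to representations $\rho$ and $r$ over $\mathbb T$.

**Proposition 4.2.** *We have $H=r\otimes_{\mathbb T}\mathrm{Hom}_{\mathbb T[G_{F'}]}(r,H)$.*

*Proof.* The argument follows Nekovář [Ne]. The reduction of $r$ is irreducible, so $\mathbb T[G_{F'}]\to\mathrm{End}(r)$ is onto. As $H$ is torsion free, it suffices to show that the multiplicity space $H_\pi$ of each $\pi$ is a sum of copies of $r_\pi$. By Proposition 2.5(1) and Chebotarev's theorem, every regular $\sigma$ satisfies:

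$(*)$ the characteristic polynomial of $r_\pi(\sigma)$ kills $\sigma$ on $H_\pi$.

The image of each $\rho_\pi^\tau$ contains a conjugate of $SL_n$ of the Witt vectors of $k_0$ [Ma]. For $\tau\in\Phi^{\rm nc}$ the adjoint representations are pairwise non-isomorphic, even residually. By Goursat's lemma, the Zariski closure of the joint image contains $\prod_{\Phi^{\rm nc}}SL_n$.

Let $\mathbf G$ be the Zariski closure of the image of $G_{F'}$ in $GL(H_\pi)\times GL(r_\pi)$. Then $(*)$ holds on every component containing a regular element. Such a component contains an element that is scalar on $r_\pi$. By $(*)$, its semisimple part is the same scalar on $H_\pi$. By Lemma 4.1, $\mathbf G$ is generated by $\mathbf G^\circ$ and these common scalars, and $(*)$ holds on $\mathbf G^\circ$.

The kernel of $\mathbf G^\circ\to GL(r_\pi)$ is therefore the unipotent radical $U$. For a Levi subgroup, the weights of $H_\pi$ are among those of the minuscule representation $r_\pi$. So $H_\pi$ is a sum of copies of $r_\pi$ for that subgroup.

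If $U\ne1$, then $\mathrm{Lie}\,U\subset\mathrm{End}(H_\pi)$ has its weights in the root lattice, so it contains some $Y\ne0$ of weight zero. For general $t$ in the maximal torus, $t\exp Y$ is not semisimple but has distinct eigenvalues on $r_\pi$. This contradicts $(*)$. ∎

### 4.3. Global deformation rings

By conjugate self-duality, the projectivization of $\bar\rho$ extends to $G_{F^+}\to PGL_n(k)\rtimes\{\pm1\}$, where $-1$ acts by transpose inverse. Write $\mathrm{ad}^0$ for the adjoint action on $\mathfrak{sl}_n$. For a finite set of primes $Q$, let $R_Q$ be the universal ring of deformations of this homomorphism that are unramified outside $S\cup Q$. It maps to the Hecke algebras of levels unramified outside $S\cup Q$.

Since $l\nmid n$, the restriction to $G_F$ of the universal deformation has a unique lift $\rho^0$ to $GL_n(R_Q)$ that reduces to $\bar\rho$ and has Teichmüller determinant. We choose its basis to lift a fixed one over $R_\emptyset$. This gives compatible maps from $R_{\mathfrak p}=R_{F_{\mathfrak p}}$ to the rings $R_Q$.

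For an $R_Q$-module $M$ of finite length, derivations $\delta:R_Q\to M$ correspond to classes
$$\xi_\delta\in H^1(G_{F^+,S\cup Q},\mathrm{ad}^0\otimes M).$$
Call $\delta$ *admissible* if $\xi_\delta$ is trivial at every place above $S$, except possibly the one below $\mathfrak p$.

**Lemma 4.3.** *For each $m$ there is a nonempty finite set $Q$ of primes outside $S$, split completely in $F'(\zeta_{l^m})$ and with regular Frobenius, such that*
$$H^1(G_{F^+,S},\mathrm{ad}^0\bar\rho(i))\to\bigoplus_{w\mid Q}H^1(G_{F^+_w},\mathrm{ad}^0\bar\rho(i))$$
*is injective for $i=0,1$.*

*Proof.* The $SL_n(k_0)$-module $\mathfrak{sl}_n(k)$ is irreducible and has zero $H^1$ (see [CHT, §2.5]). So its $H^0$ and $H^1$ for $\Gamma$ vanish. As $\Gamma\cong\mathrm{Gal}(F_\rho(\zeta_{l^m})/F'(\zeta_{l^m}))$, inflation-restriction shows that a nonzero class $\xi$ stays nonzero on $G_{F_\rho(\zeta_{l^m})}$. Its values on that group span $\mathfrak{sl}_n(k)$.

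Take a regular $\sigma\in G_{F'(\zeta_{l^m})}$. Then $(\sigma-1)\mathfrak{sl}_n\ne\mathfrak{sl}_n$. After multiplying $\sigma$ by an element of $G_{F_\rho(\zeta_{l^m})}$, we have $\xi(\sigma)\notin(\sigma-1)\mathfrak{sl}_n$. Chebotarev's theorem gives a prime that detects $\xi$, and we repeat. ∎

Fix such a set $Q$, and put $R=R_Q$. At a place $w$ of $F$ above $Q$, we have as usual $\rho^0|_{G_{F_w}}=\bigoplus_j\chi_{w,j}$. We order the characters according to the chosen $\bar\eta$. Let $T'=\prod_{q\in Q}(T\cap G^{\rm der})(\mathbb Q_q)$, and define
$$\chi_Q:T'\to R^\times,\qquad\chi_Q(t)=\prod_w\prod_j\chi_{w,j}(t_{w,j}).$$
Here $w$ runs over one place from each conjugate pair. The choice does not matter, by conjugate self-duality.

**Lemma 4.4.**

1. *The values of $\chi_Q$ topologically generate $R$ over $\mathcal O$.*
2. *Let $M$ be an $R/l^m$-module of finite length, and $\delta_0:R_{\mathfrak p}\to M$ a derivation. There is an admissible $\delta:R\to M$ whose restriction to $R_{\mathfrak p}$ is $\delta_0+\sum_bX_b\otimes\omega_b$, for some derivations $X_b:R_{\mathfrak p}\to R_{\mathfrak p}$ and some $\omega_b\in M$.*

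*Proof.* A $k$-valued derivation that kills the values of $\chi_Q$ gives a class that is trivial above $Q$. It is zero by Lemma 4.3, which proves (1).

For $w\mid Q$, the functor $M\mapsto H^0(G_{F_w^+},\mathrm{ad}^0(1)\otimes M)$ is exact on $R/l^m$-modules, being the diagonal part. By Lemma 4.3 and induction on length, $H^1(G_{F^+,S\cup Q},\mathrm{ad}^0(1)\otimes M^\vee)$ injects into its localizations above $Q$. By Poitou–Tate duality, $H^1(G_{F^+,S\cup Q},\mathrm{ad}^0\otimes M)$ surjects onto the sum of the local groups above $S$.

Derivations of $R_{\mathfrak p}$ are local cocycles. The coboundaries have the form $\sum X_b\otimes\omega_b$, where the $X_b$ are the vector fields of conjugation. This proves (2). ∎

### 4.4. Modules at Taylor–Wiles level

Let $J$ now denote the composite of the functors of §2.6 for $q\in Q$. Recall that, for the pro-$q$ Iwahori subgroup $I_1$, the space $V^{I_1}$ maps isomorphically onto the $(T\cap I_1)$-invariants of the Jacquet module. So $J(V)$ is a direct summand of $V^{I_1}$ in the cases below.

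Let $\mathbb T$ be the Hecke algebra at level $K(1)$ at $\mathfrak p$ and $I_1$ at $Q$. Write $\rho=\rho^0\otimes\nu$, with $\nu:G_F\to1+\mathfrak m\mathbb T$. Put
$$\Pi=\mathrm{Hom}_{\mathbb T[G_{F'}]}\big(r,\ JH^d(X_{K^{\mathfrak p,Q}},\mathcal O)_{\mathfrak m}\big)\otimes(\nu_{\mathfrak p}^{-1}\circ\det),$$
$$W=W(\Pi),\qquad\overline W=W/l^m.$$
The twist does not change $W$.

Let $\Delta$ be the Sylow $l$-subgroup of $\prod_QT(\mathbb Z_q)$. Let $\mathbb T_0$ be the image of $R_\emptyset$ in $\prod_\pi\bar E$, where $\pi$ runs over the representations in the cohomology of level $K^{\mathfrak p}K(1)$ with $\bar\rho_\pi\cong\bar\rho$. This ring is independent of $m$ and $Q$.

**Lemma 4.5.**

1. *$\Pi$ is a family, and every irreducible subrepresentation of $H^d(X_{K^{\mathfrak p}},k)_{\mathfrak m}$ embeds in $\Pi/l$.*
2. *We have $\overline W^\Delta=W^\Delta/l^m$, and $R$ acts on $W^\Delta$ through $\mathbb T_0$.*

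*Proof.* Theorem 2.1 shows that $\Pi$ is a family. As $q\equiv1\pmod l$, the Iwahori–Hecke algebra over $k$ is the group algebra of the extended affine Weyl group. The finite Weyl group fixes spherical vectors, and it permutes the generalized eigenspaces of the conjugates of $\bar\eta$ simply transitively. So the spherical vectors inject into $J$.

By Proposition 4.2, an irreducible subrepresentation therefore embeds in the untwisted version of $\Pi/l$. We may choose an embedding killed by $\mathfrak m$, and the twist is trivial on its image. This proves (1).

Taking $\Delta$-invariants amounts to passing to Iwahori level at $Q$. By §4.1 this commutes with reduction modulo $l^m$. A representation $\pi_q$ occurring at that level has residually distinct Satake parameters, so no two have ratio $q$. Hence $\pi_q$ is unramified, which proves (2). ∎

Choose a free abelian group $\Theta=\Theta'\times\Theta_Z$ of finite rank, with two homomorphisms:

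- $\Theta'\to T'$, surjective modulo the prime-to-$l$ part of the maximal compact subgroup;
- $\Theta_Z\to Z(\mathbb Q_{S\cup Q})$, whose image in the finite group through which $Z(\mathbb A_f)$ acts at our level is the Sylow $l$-subgroup.

Let $(\theta_i)$ be a basis adapted to this product. The group $\Theta$ acts on $W$ through its action on cohomology. By Theorem 2.1, $\Theta'$ acts by $\chi_Q$ up to powers of the primes in $Q$, hence by $\chi_Q$ on $\overline W$.

Put $R^+=R[[\Theta_Z\otimes\mathbb Z_l]]$. By Lemma 4.4(1), it is a quotient of a completion of $\mathcal O[\Theta]$. So $R^+$ and $\Lambda[\Theta]$ have the same image $\bar R$ in $\mathrm{End}(\overline W)$. We extend derivations of $R$ to $R^+$ by zero on $\Theta_Z$.

Up to scalars, the Frobenius values of $\chi_\pi$ and $\det\rho$ are given by central elements. Also, $n$-th roots of $1$-units exist and are unique. So the matrix entries of $r$ act on $\overline W$ through $\bar R$, and we may regard $r$ as a representation over $\bar R$.

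### 4.5. The reciprocity law

Let $\mathsf E=\mathrm{Ext}^1_{\Lambda[\Theta]}(\overline W,\overline W)$, which is an $\bar R$-module. Let $\varepsilon_i\in\mathsf E$ be the class of $\overline W[y]/(y^2)$, on which $\theta_i$ acts as $(1+y)\theta_i$ and the other generators act as before.

**Theorem 4.6.** *Let $M$ be a finite $\bar R$-module and $\delta:R\to M$ an admissible derivation. Then*
$$\sum_i\varepsilon_i\otimes\theta_i^{-1}\delta(\theta_i)=0\quad\text{in }\ \mathsf E\otimes_{\bar R}M.$$

*Proof.* **The class $c$.** The tower $X_{K^{\mathfrak p,Q}}$ extends to a tower of smooth proper schemes over $Y=\operatorname{Spec}\mathcal O_{F'}[1/(S\cup Q)]$. So do $\omega$ and the actions of $GL_n(F_{\mathfrak p})$, $G(\mathbb Q_Q)$ and $Z(\mathbb Q_S)$.

Apply the exact functors $J$ and $W(\cdot)$ to the derived direct image of $\Lambda$ on $Y$, and restrict the remaining action to $\Theta$. By Theorem 2.4(2) we get a locally constant sheaf in degree $d$. It has $\mathsf H=r\otimes_{\bar R}\overline W$ as a direct summand. So $\lambda$ gives an element of $\mathrm{Ext}^2(\mathsf H,\mathsf H(1))$, computed in étale sheaves of $\Lambda[\Theta]$-modules on $Y$.

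The left and right actions of $\bar R$ on $\mathrm{Ext}^j_{\Lambda[\Theta]}(\overline W,\overline W)$ agree, because $\Lambda[\Theta]$ is commutative and surjects onto $\bar R$. The local-to-global spectral sequence therefore reads
$$H^i\big(Y,\ \mathrm{End}(r)(1)\otimes_{\bar R}\mathrm{Ext}^j_{\Lambda[\Theta]}(\overline W,\overline W)\big)\Longrightarrow\mathrm{Ext}^{i+j}(\mathsf H,\mathsf H(1)).$$
By Proposition 2.3, $\lambda$ vanishes at a geometric point, so its $(0,2)$-component is zero. It thus has a well-defined $(1,1)$-component
$$c\in H^1\big(G_{F',S\cup Q},\ \mathrm{End}(r)(1)\otimes_{\bar R}\mathsf E\big).$$

**Places above $\mathfrak p$ and $\mathfrak p^c$.** By Proposition 2.3, the restriction of $\lambda$ comes from the $(2,0)$-term of the local spectral sequence. So $c_v=0$.

**Places above $Q$.** Let $v\mid q\in Q$. The eigenvalues of $r(\varphi)$ are residually distinct. So the filtration of Proposition 2.5 is split on $\mathsf H$ by the weight spaces of $r$, and the off-diagonal part of $\mathrm{End}(r)$ has no local cohomology.

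On the weight space of $x$, the morphism $\lambda$ is cup product with the class in $H^2(\Theta\times G_{\mathbb Q_q},\Lambda(1))$ of Proposition 2.5(2). Choose an $l^m$-th root $\tilde\kappa:\Theta\to C^\times$ of $\kappa_x$. The mixed component of this class is then $(\sigma,\theta)\mapsto\sigma(\tilde\kappa(\theta))/\tilde\kappa(\theta)$, up to a universal sign. Writing $[a]$ for the Kummer class of $a\in\mathbb Q_q^\times$, we find that the $x$-entry of $c_v$ is
$$\pm\sum_i[\kappa_x(\theta_i)]\otimes\varepsilon_i.$$

**Summing invariants.** Let $\mathrm{ad}^0$ act on $r$ through the factor $\wedge^{a}\rho^{\tau_0}$, where $a=a_{\tau_0}$. Cup product with $\xi_\delta|_{G_{F'}}$, followed by the trace, sends $c$ to a class in $H^2(G_{F'},(\mathsf E\otimes M)(1))$. Its local invariants sum to zero. They vanish outside $S\cup Q$. Above $S$ they vanish too, since either $c$ or $\xi_\delta$ is locally trivial.

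Let $v\mid q\in Q$ lie above the place $w$ of $F$, and put $\xi_j=\chi_{w,j}^{-1}\delta(\chi_{w,j})$. These are homomorphisms $\mathbb Q_q^\times\to M$ with sum zero. By local class field theory, the invariant at $v$ is
$$\pm\sum_i\varepsilon_i\otimes\sum_x\sum_{j\in I_x}\xi_j(\kappa_x(\theta_i)).$$
On $\Theta_Z$ each $\kappa_x$ is trivial. For $t\in T'$ we have $\kappa_x(t)=\prod_{j\in I_x}t_{w,j}^{\pm n[D:F]}$, and
$$\sum_{\#I=a}\ \sum_{j,j'\in I}\xi_j(t_{w,j'})=\binom{n-2}{a-1}\sum_j\xi_j(t_{w,j}).$$
Each place of $F^+$ above $Q$ lies below $[F':F^+]$ places $v$. The sum of all the invariants is therefore
$$\pm\,[F':F^+]\,n\,[D:F]\binom{n-2}{a-1}\prod_{\tau\ne\tau_0}\binom n{a_\tau}\cdot\sum_i\varepsilon_i\otimes\theta_i^{-1}\delta(\theta_i).$$
The constant is prime to $l$. ∎

## 5. Commutative algebra lemmas

**Lemma 5.1.** *Let $A$ be a complete noetherian local $\mathcal O$-algebra with residue field $k$. Let $\mathbf s$ be a regular sequence such that $A/(\mathbf s)$ is finite flat over $\mathcal O$. Let $M$ be a finite $A$-module that is free at the primes of $(A/(\mathbf s))[1/l]$, and suppose that $M/\mathbf sM$ is $\mathcal O$-torsion free. Then $M$ is maximal Cohen–Macaulay or zero.*

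*Proof.* The Koszul homology $H_i(\mathbf s;M)$ has finite length for $i>0$. So the Euler characteristic of the Koszul complex of $(l,\mathbf s)$ on $M$ is the $\mathcal O$-rank of $M/\mathbf sM$. By torsion freeness, this is the length of $M/(l,\mathbf s)M$. By Serre's theorem on partial Euler characteristics [BrH, §4.7], the system of parameters $(l,\mathbf s)$ is $M$-regular. ∎

For the second lemma write $R_{\mathfrak p}=A/(f_1,\dots,f_e)$. Here $A=\mathcal O[[z_1,\dots,z_g]]$, and the $f_j$ form a regular sequence in $lA+\mathfrak m_A^2$. Let $\partial f$ be the $e\times g$ Jacobian matrix. We keep the notation $R^+$, $\overline W$, $\bar R$, $\mathsf E$ and $\varepsilon_i$ of section 4.

**Lemma 5.2.** *Suppose that:*

1. *There is a derivation $\delta:R^+\to\Omega_{R_{\mathfrak p}}\otimes\bar R$ with $\sum_i\varepsilon_i\otimes\theta_i^{-1}\delta(\theta_i)=0$, whose restriction to $R_{\mathfrak p}$ is $d+\sum_bX_b\otimes\omega_b$ for some derivations $X_b$ of $R_{\mathfrak p}$.*
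2. *The image of $\partial f:\overline W^g\to\overline W^e$ contains the $\bar R$-socle of $\overline W^e$.*

*Then $\overline W$ has finite projective dimension over $R_{\mathfrak p}$.*

*Proof.* Let $A_\Theta$ be the completion of $\mathcal O[\Theta]$ that surjects onto $R^+$, and lift $A\to R^+$ to $A\to A_\Theta$. On a self-extension of $\overline W$, the element $f_j$ induces a map from the quotient to the submodule. This defines $\bar R$-linear maps $o_j:\mathsf E\to\mathrm{End}_{\bar R}(\overline W)$, with
$$o_j(\varepsilon_i)=\theta_i\,\partial f_j/\partial\theta_i.$$

We have $\Omega_{R_{\mathfrak p}}\otimes\bar R=\bar R^g/\langle df_1,\dots,df_e\rangle$. Lift $\delta$ to a derivation $\tilde\delta:A_\Theta\to\bar R^g$. By (1) there are $\gamma_h\in\mathsf E$ with
$$\sum_i\varepsilon_i\otimes\theta_i^{-1}\tilde\delta(\theta_i)=\sum_h\gamma_h\otimes df_h.$$
Applying $o_j$ and the chain rule gives
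$$\tilde\delta(f_j)=\sum_ho_j(\gamma_h)\,df_h.$$

On the other hand, on $A$ we can write
$$\tilde\delta=d+\sum_b\tilde X_b\otimes\tilde\omega_b+\sum_hY_h\otimes df_h.$$
Here the $\tilde X_b$ are derivations of $A$ preserving the ideal $(f)$, and the $Y_h:A\to\bar R$ are derivations. Hence
$$\tilde\delta(f_j)=df_j+\sum_hY_h(f_j)\,df_h.$$

Comparing the two formulas, the matrix $(o_j(\gamma_h))-1-(Y_h(f_j))$ kills the image of $\partial f$. Each $Y_h(f_j)$ lies in the maximal ideal, since $f_j\in lA+\mathfrak m_A^2$. By (2), the matrix $(o_j(\gamma_h))$ is therefore the identity on the socle.

The classes $\gamma_h$ together define an extension of $A$-modules
$$0\to\overline W^e\to\widetilde W\to\overline W\to0.$$
Multiplication on $\widetilde W$ induces a map $(f)/(f)^2\otimes\overline W=\overline W^e\to\overline W^e$. It is the identity on the socle, so it is bijective. Thus the identity lies in the image of the first map in the change of rings sequence
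$$\mathrm{Ext}^1_A(\overline W,\overline W^e)\to\mathrm{Hom}_{R_{\mathfrak p}}(\overline W^e,\overline W^e)\to\mathrm{Ext}^2_{R_{\mathfrak p}}(\overline W,\overline W^e).$$

The second map sends the identity, up to sign, to the tuple of cohomology operators of $f_1,\dots,f_e$ [AS]. So these operators act as zero on $\mathrm{Ext}^*_{R_{\mathfrak p}}(\overline W,k)$. By Gulliksen's theorem [Gu], this module is finitely generated over the polynomial ring in them. It is therefore finite dimensional. ∎

## 6. Ihara's lemma

### 6.1. Statements

**Theorem 6.1.** *Under the hypotheses of Theorem 1.1, if $m$ is large enough and $Q$ is as in Lemma 4.3, then $W$ has finite projective dimension over $R_{\mathfrak p}$.*

Theorem 1.1 follows at once from this, Theorem 3.3 and Lemma 4.5(1).

**Remark 6.2.** Theorem 1.1 also holds for the local system of any finite dimensional smooth $k$-representation of the level at $l$. Indeed, by Hochschild–Serre and §4.1, the localized cohomology of such a system embeds in a sum of copies of the localized cohomology with constant coefficients at a deeper level.

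### 6.2. The proof

The points of $\mathbb T_0[1/l]$ map to smooth points of $R_{\mathfrak p}[1/l]$. So the cokernel of $\partial f:\mathbb T_0^g\to\mathbb T_0^e$ is killed by some $l^{m_0}$, which does not depend on $m$ or $Q$. Choose $m>m_0$, and then choose $Q$.

Apply Lemma 4.4(2) to $M=\Omega_{R_{\mathfrak p}}\otimes\bar R$ and $\delta_0=d$. By Theorem 4.6, the resulting derivation satisfies condition (1) of Lemma 5.2.

Since $l\nmid n$, the group $\Delta$ is the product of its intersections with $T'$ and with the centre. So it acts on $\overline W$ through $\bar R$, and it fixes the socle. By Lemma 4.5(2), the socle is contained in
$$l^{m-1}(W^\Delta/l^m)\subset l^{m_0}(W^\Delta/l^m).$$
As $W^\Delta$ is a $\mathbb T_0$-module, condition (2) holds as well.

Thus $W/l^m$ has finite projective dimension. The module $W$ is torsion free, and $l^m$ kills $\mathrm{Tor}_i^{R_{\mathfrak p}}(W,k)$. So this group injects into $\mathrm{Tor}_i^{R_{\mathfrak p}}(W/l^m,k)$, and it vanishes for large $i$. This proves Theorems 6.1 and 1.1. ∎

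### 6.3. Degeneracy maps

*Proof of Corollary 1.2.* Let $H=H^d(X_{K^{\mathfrak p}},k)_{\mathfrak m}$. Let $\mathcal U$ be the compact induction of the trivial representation of $K_{\mathfrak p}$, with endomorphism ring the spherical Hecke algebra $\mathcal Z$. Take $\psi$ unramified.

By Shintani's formula, $\mathcal U_{N,\psi}$ is free over $\mathcal Z$ on the spherical vector. By [Mo], $\mathcal U$ is flat over $\mathcal Z$ and its fibres embed in their Whittaker spaces. So every irreducible subrepresentation of $H^{K_{\mathfrak p}}\otimes_{\mathcal Z}\mathcal U$ is generic.

Suppose that $H^{K_{\mathfrak p}}\to H_{N,\psi}$ has a kernel. It contains a nonzero vector killed by $\mathfrak m$, which is a $\mathcal Z$-eigenvector by Theorem 2.1. This vector generates a representation with no generic constituent, contradicting Theorem 1.1.

Hence $H^{K_{\mathfrak p}}\otimes_{\mathcal Z}\mathcal U\to H$ is injective on Whittaker coinvariants, and so it is injective. Now take Iwahori invariants. Those of $\mathcal U$ are free of rank $n!$ over $\mathcal Z$, and a basis gives the degeneracy maps. ∎

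### 6.4. Definite unitary groups

*Proof of Corollary 1.3.* Write $G'$ for the definite group, and let $\Psi=\{\tau_1,\tau_2\}$. As in [Ya, Lemma 4.2], choose an inner form $G$ with $G(\mathbb A_f)\cong G'(\mathbb A_f)$ that has signature $(1,n-1)$ at $\tau_1$, has signature $(n-1,1)$ at $\tau_2$, and is definite elsewhere. By Chebotarev's theorem, choose $q\notin S$ split in $F_0$, and an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_q$, such that $\tau_1$ and $\tau_2$ induce the same place $w$ of $F$.

By [DHKZ], $R\Gamma(X_{K^q},k)[d]$ is the stalk at the trivial bundle of $T_\mu\mathcal F$, compatibly with the Hecke action away from $q$. Here $T_\mu$ is the geometric Hecke operator, and the stalks of $\mathcal F$ are the cohomology of the Igusa varieties.

Forget the Weil group action. By compatibility with Weil restriction [FS, IX.6], $T_\mu$ is a central translate of the Hecke operator of $\mathrm{std}\otimes\mathrm{std}^\vee$ for $GL_n$ over $F_w$. As $l\nmid n$, the trivial representation is a direct summand of $\mathrm{std}\otimes\mathrm{std}^\vee$. So the basic stalk of $\mathcal F$ is a direct summand of $R\Gamma(X_{K^q},k)[d]$.

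By basic uniformization [RZ, Theorem 6.30], the basic Igusa variety is a union of copies of the Shimura set of the definite inner form that agrees with $G$ at all finite places. By the Hasse principle this form is $G'$. Thus the smooth $k$-valued functions on $G'(\mathbb Q)\backslash G'(\mathbb A_f)/K^q$ embed in $H^d(X_{K^q},k)$, compatibly with the Hecke action away from $q$.

An irreducible $GL_n(F_{\mathfrak p})$-subrepresentation lands in the cohomology of some finite level at $q$. Theorem 1.1, applied with $S\cup\{q\}$, shows that it is generic. ∎
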